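\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\HFKa}{\widehat{HFK}}
\newcommand{\HFred}{HF_{\red}}

\title{Seifert fibered surgeries and the Alexander polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no Dehn surgery on a non-trivial knot in $S^3$ with
Alexander polynomial one is Seifert fibered. More generally, the
hyperbolic knots with any given Alexander polynomial yield, taken
together, only finitely many Seifert fibered spaces, at finitely many
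slopes, and those which yield any have bounded genus. The proofs rest on
an inequality which bounds the product of the orders of the exceptional
fibers in terms of the slope and the Seifert form of the knot.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{Mutation}, Ozsv\'ath and Szab\'o calculated the top knot Floer
homology groups of several families of knots with trivial Alexander
polynomial, and drew consequences for Dehn surgery. They showed that
$1/q$ surgery on a non-trivial Kinoshita-Terasaka or Conway knot is not
Seifert fibered, and that the same is true of integral surgery on a
non-trivial odd three-strand pretzel knot with trivial Alexander
polynomial. The principle behind these results, developed
in~\cite{SurgSeif}, is that a knot should not have a Seifert fibered
surgery if its Alexander polynomial sees too little of it.

Wu~\cite{Wu} and Gainullin~\cite{Gainullin} extended the Floer-theoretic
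obstructions to rational slopes. Their results carry hypotheses, for
instance on the slope or on the orientation of the Seifert fibered space.
Without these, a cancellation can occur in the top knot Floer homology
group, and the argument no longer bounds the genus by the degree of the
Alexander polynomial (see Subsection~\ref{subsec:Remarks}).

In this paper we prove two forms of the principle which hold for all
slopes and both orientations. Throughout, $\Delta_K$ is the symmetrized
Alexander polynomial of $K\subset S^3$, normalized by $\Delta_K(1)=1$;
$\deg\Delta_K$ is its top exponent; and $g(K)$ is the Seifert genus.
Slopes are written $p/q$ in lowest terms, with $p\geq 0$ and $q\neq 0$.

\subsection{Knots with trivial Alexander polynomial}

\begin{theorem}
\label{thm:Trivial}
Let $K\subset S^3$ be a non-trivial knot with $\Delta_K=1$. Then
$S^3_r(K)$ is not Seifert fibered for any $r\in\Q$.
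\end{theorem}

This includes the statements from~\cite{Mutation} recalled above. For
slopes $1/q$ it can be read off from Casson's invariant
(compare~\cite{FS,NW}); the point is to treat all slopes.

\subsection{Knots with a given Alexander polynomial}

For other polynomials we have the following finiteness theorem. Note that
the Alexander polynomial by itself gives no upper bound on the genus of a
hyperbolic knot.

\begin{theorem}
\label{thm:Finite}
Fix a Laurent polynomial $\Delta$. There are only finitely many pairs
$(r,Y)$, consisting of a rational number and an oriented Seifert fibered
space, such that $Y\cong S^3_r(K)$ for some hyperbolic knot $K$ with
$\Delta_K=\Delta$. Moreover, the genera of all such knots $K$ are bounded.
\end{theorem}

Some hypothesis on $K$ is needed, since a torus knot has infinitely many
Seifert fibered surgeries~\cite{Moser}.

\subsection{The orders of the exceptional fibers}

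Let $\sigma_K(\omega)$ be the Tristram-Levine signature, with the
convention that $\sigma_K(-1)=-2$ for the right-handed trefoil. For $p>0$
put
$$
c_{p/q}(K)=4q\,\Delta_K''(1)+\sum_{\omega^p=1}\sigma_K(\omega).
$$
Both theorems depend on the following inequality.

\begin{theorem}
\label{thm:Inequality}
Suppose that $p>0$ and that $S^3_{p/q}(K)$ is Seifert fibered over $S^2$,
with Euler number $e$ and with $n\geq 3$ exceptional fibers, of orders
$a_1,\dots,a_n$. Then
$$
a_1\cdots a_n<22\cdot \sgn(e)\cdot c_{p/q}(K).
$$
\end{theorem}

When the signatures vanish, the right-hand side does not grow with $p$,
and we get explicit bounds which do not involve the genus.

\begin{cor}
\label{cor:NoRoots}
Let $K$ be a non-trivial knot whose Alexander polynomial has no root on
the unit circle. If $S^3_{p/q}(K)$ is Seifert fibered, then its base is
$S^2$, it has $n\geq 3$ exceptional fibers, and their orders satisfy
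$$
a_1\cdots a_n<88\,|q\,\Delta_K''(1)|
\qquad\text{and}\qquad
0<p<n\,a_1\cdots a_n.
$$
In particular, if $\Delta_K''(1)=0$, then $K$ has no Seifert fibered
surgery.
\end{cor}

\noindent{\bf Further remarks.}
The number $c_{p/q}(K)$ combines the Casson-Walker and Casson-Gordon
invariants of the surgered manifold. The idea of playing these two
invariants against each other is due to Boyer and Lines~\cite{BL}, and
the same combination occurs in the equivariant Casson invariant of
Ruberman and Saveliev~\cite{RS}. Reidemeister torsion, which we use in
Section~\ref{sec:Finite}, was applied to Seifert fibered surgeries by
Kadokami~\cite{Kadokami}, and was combined with the Casson-Walker
invariant for particular polynomials and slopes by Kadokami, Maruyama and
Sakai~\cite{KMS}.

Our results fall short of the main conjectures in the subject. We do not
prove that Seifert fibered surgeries on hyperbolic knots are integral, or
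that the number of exceptional fibers has a universal bound. Nor do we
prove that $\deg\Delta_K=g(K)$ for every knot with a Seifert fibered
surgery.

\section{Invariants of surgeries and of Seifert fibered spaces}
\label{sec:Tools}

In Subsection~\ref{subsec:Seifert} we fix conventions for Seifert fibered
spaces, and deal with the cases not covered by
Theorem~\ref{thm:Inequality}. In Subsections~\ref{subsec:CW}
and~\ref{subsec:Torsion} we recall formulas for three classical
invariants. In Subsection~\ref{subsec:Floer} we extract a genus bound
from Floer homology, which is always taken with coefficients in $\Z/2\Z$.

\subsection{Seifert fibered spaces}
\label{subsec:Seifert}

An oriented Seifert fibered space $Y$ over $S^2$, with invariants
$(a_1,b_1),\dots,(a_n,b_n)$, is given by surgery on a $0$-framed unknot
together with $n$ of its meridians, with coefficients $-a_i/b_i$. Put
$$
e=\sum_{i}\frac{b_i}{a_i},\qquad A=a_1\cdots a_n.
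$$
The space is determined by $e$, the $a_i$, and the $b_i$ modulo $a_i$.
Its first homology is finite exactly when $e\neq 0$, and then has order
$A|e|$. The same invariants are used over other bases. We write $h$ for
the homology class of a regular fiber and $f_i$ for that of the $i$th
exceptional fiber, so that $h=a_if_i$. We have
\begin{equation}
\label{eq:OrbHomology}
H_1(Y)/\langle h\rangle\cong
\Big(\bigoplus_{i}\Z/a_i\Z\Big)\Big/\big\langle(1,\dots,1)\big\rangle.
\end{equation}
In particular, if $H_1(Y)$ is cyclic, no prime divides three of the $a_i$.

A Seifert fibered space with cyclic first homology has base $S^2$ or
$\RP^2$. In the second case its first homology has order $4A$, and it is
an $L$-space~\cite{BGW}. Lens spaces, among which we include $S^3$, are
also $L$-spaces. Thus, when $p>0$, a Seifert fibered surgery which is not
an $L$-space fibers over $S^2$ with at least three exceptional fibers.

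\begin{lemma}
\label{lemma:Easy}
Let $K$ be a non-trivial knot. If $K$ has an $L$-space surgery, or if
$S^3_0(K)$ is Seifert fibered, then $\deg\Delta_K=g(K)$ and $\Delta_K$
has a root on the unit circle. In the second case, $S^3_0(K)$ is the
mapping torus of a periodic map of a surface of genus $g(K)$.
\end{lemma}

\begin{proof}
Write $g=g(K)$ and $\Delta_K=\sum\alpha_kT^k$. If $K$ has an $L$-space
surgery, then $\alpha_g=1$ and $|\alpha_k|\leq 1$ for all $k$,
by~\cite{NoteLens,Genus,Rational}. The average of $\Delta_K$ over the
solutions of $z^g=-1$ is $\alpha_0-2\alpha_g<0$. Since $\Delta_K$ is real
on the unit circle and $\Delta_K(1)=1$, it has a root there.

If $S^3_0(K)$ is Seifert fibered, then its base is $S^2$ and $e=0$, so it
is a surface bundle with periodic monodromy. By Gabai's
theorem~\cite{Gabai} the fiber has genus $g$. Up to a unit, $\Delta_K$ is
the characteristic polynomial of the monodromy, so it has $2g>0$ roots,
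all of which are roots of unity.
\end{proof}

\subsection{The Casson-Walker and Casson-Gordon invariants}
\label{subsec:CW}

We write $s(b,a)$ for the Dedekind sum. It is odd in $b$, and unchanged
when $b$ is replaced by its inverse modulo $a$. We also use the standard
facts~\cite{RG}
\begin{equation}
\label{eq:Dedekind}
12\,|s(b,a)|\leq\frac{(a-1)(a-2)}{a},\qquad
12\,s(2,a)=\frac{(a-1)(a-5)}{2a},
\end{equation}
the second for odd $a$. By reciprocity, $12\,s(q,p)=p/q+O(1)$ when $q$ is
fixed and $p\to\infty$.

For a Seifert fibered space over an orientable base, define
$$
\theta(Y)=\frac{e}{3}-\sgn(e)-4\sum_{i}s(b_i,a_i).
$$

Let $\lambda$ be the Casson-Walker invariant, normalized to agree with
Casson's invariant on integral homology spheres. If $J$ is a knot in an
integral homology sphere $Z$ and $p>0$, then~\cite{BL,Walker}
\begin{equation}
\label{eq:CWSurgery}
\lambda(Z_{p/q}(J))=\lambda(Z)-\frac12\,s(q,p)+\frac{q}{2p}\,\Delta_J''(1).
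\end{equation}
For a Seifert fibered space over $S^2$ with $e\neq0$, Lescop's formula
\cite[Proposition~6.1.1]{Lescop} reads, in our conventions,
\begin{equation}
\label{eq:CWSeifert}
\lambda(Y)=\frac{1}{24\,e}\Big(n-2-\sum_i\frac{1}{a_i^2}\Big)
-\frac{\theta(Y)}{8}.
\end{equation}

Now let $Y$ be any closed, oriented three-manifold with
$H_1(Y)\cong\Z/p\Z$, where $p>0$, and let $\widetilde Y$ be its universal
abelian cover. The total Casson-Gordon invariant of $Y$ is the signature
defect of this cover,
$$
\rho(Y)=\eta(\widetilde Y)-p\,\eta(Y).
$$
Here $\eta$ is the eta invariant of the signature operator~\cite{APS},
for any metric on $Y$ and its pull-back. The surgery formula~\cite{BL} is
\begin{equation}
\label{eq:CGSurgery}
\rho(S^3_{p/q}(K))=-4p\,s(q,p)-\sum_{\omega^p=1}\sigma_K(\omega).
\end{equation}

Consider a Seifert fibered space over a good orientable orbifold, with a
metric for which the base and the connection have constant curvature. By
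Ouyang's calculation~\cite{Ouyang}, its eta invariant tends to $\theta$
as the length of the fibers tends to zero. Such metrics pull back to
metrics of the same kind. Hence, if $Y$ fibers over $S^2$ with at least
three exceptional fibers, and $\widetilde Y$ has the lifted fibration,
\begin{equation}
\label{eq:CGSeifert}
\rho(Y)=\theta(\widetilde Y)-p\,\theta(Y).
\end{equation}

\subsection{Reidemeister torsion}
\label{subsec:Torsion}

Let $Y=S^3_{p/q}(K)$ with $p>0$. The class $\kappa$ of the core of the
surgery generates $H_1(Y)$, and the meridian of $K$ represents
$\pm q\kappa$. Let $\xi\colon H_1(Y)\to\C^*$ be a non-trivial character,
and put $\zeta=\xi(\kappa)$. The absolute value of the Reidemeister
torsion of $(Y,\xi)$ can be computed from the surgery description. If $Y$
is Seifert fibered over $S^2$ and $\xi(h)\neq1$, it can also be computed
from the fibration. The two standard formulas (see~\cite{Turaev}) give
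\begin{equation}
\label{eq:Torsion}
\frac{|\Delta_K(\zeta^q)|}{|\zeta^q-1|\,|\zeta-1|}
=\frac{|\xi(h)-1|^{n-2}}{\prod_{i=1}^n|\xi(f_i)-1|}.
\end{equation}

\subsection{A genus bound}
\label{subsec:Floer}

Let $A^+_s$ be the quotient $C\{\max(i,j-s)\geq0\}$ of the knot Floer
complex of $K$, and let $v_s\colon H_*(A_s^+)\to HF^+(S^3)$ be the map
induced by the projection onto $C\{i\geq 0\}$. The group $H_*(A^+_s)$ is
the sum of a tower in even degrees and a finite-dimensional part
$A_s^{\red}$. On the tower, $v_s$ is multiplication by $U^{V_s}$, where
$V_s\geq V_{s+1}\geq0$; see~\cite{NiWu}.

We need the following consequence of the rational surgery
formula~\cite{Rational}, for which see~\cite{NiWu,Gainullin}. If $p/q>0$,
then $\HFred(S^3_{p/q}(K))$ contains $q$ copies of
$\bigoplus_{s\in\Z}A_s^{\red}$, with the same $\Z/2\Z$-grading, and it is
equal to their sum when $p/q\geq 2g(K)-1$.

The next lemma records what the argument of~\cite{SurgSeif,Wu,Gainullin}
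gives when no assumption is made on the orientation or the size of the
slope.

\begin{lemma}
\label{lemma:Genus}
If $p/q>0$ and $Y=S^3_{p/q}(K)$ is Seifert fibered, then
$$
g(K)\leq\deg\Delta_K+\dim\HFred(Y).
$$
\end{lemma}

\begin{proof}
Put $g=g(K)$ and $D=\deg\Delta_K$, and assume $D<g$. The map $v_s$ is
surjective, so its kernel is the homology of $C\{i<0,\ j\geq s\}$. Taking
Euler characteristics, with $\Delta_K=\sum\alpha_kT^k$, we find that
\begin{equation}
\label{eq:Euler}
V_s+\chi(A_s^{\red})=\sum_{k>s}(k-s)\,\alpha_k=0
\qquad\text{for } s\geq D.
\end{equation}
The kernel of $v_{g-1}$ is $\HFKa(K,g)$, which is non-zero~\cite{Genus}.
Thus
\begin{equation}
\label{eq:Top}
V_{g-1}+\dim A_{g-1}^{\red}=\dim\HFKa(K,g)>0.
\end{equation}

The group $\HFred(Y)$ is supported in a single $\Z/2\Z$-grading:
by~\cite{Plumbed} if the base is $S^2$, and because it vanishes if the
base is $\RP^2$. So all the groups $A_s^{\red}$ are supported in that
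grading. By Equations~\eqref{eq:Euler} and~\eqref{eq:Top}, it must be the
odd one. Then $\dim A_s^{\red}=V_s$ for $s\geq D$, and $V_{g-1}\geq1$.
Since the $V_s$ are non-increasing, $A_s^{\red}\neq0$ for all
$D\leq s<g$, and therefore $\dim\HFred(Y)\geq g-D$.
\end{proof}

\section{Calculations for Seifert fibered spaces}
\label{sec:Calc}

For a closed, oriented three-manifold with $H_1(Y)\cong\Z/p\Z$ and $p>0$,
define
$$
c(Y)=8p\,\lambda(Y)-\rho(Y).
$$
This changes sign when the orientation is reversed. For an integral
homology sphere it is $8\lambda(Y)$.

\begin{prop}
\label{prop:Estimate}
Let $Y$ be Seifert fibered over $S^2$ with $n\geq3$ exceptional fibers,
and suppose that $H_1(Y)$ is finite cyclic. Then
$A<22\cdot\sgn(e)\cdot c(Y)$.
\end{prop}

\begin{proof}
We may assume $e<0$, so that $p=-Ae$. When we combine
Equations~\eqref{eq:CWSeifert} and~\eqref{eq:CGSeifert}, the terms
$\theta(Y)$ cancel, leaving
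$$
-3\,c(Y)=A\Big(n-2-\sum_i\frac1{a_i^2}\Big)+3\,\theta(\widetilde Y).
$$

We next describe the fibration of $\widetilde Y$. Put
$$
L=\lcm(a_1,\dots,a_n),\qquad L_i=\lcm\{a_j\mid j\neq i\},\qquad
d_i=\gcd(a_i,L_i).
$$
The group in Equation~\eqref{eq:OrbHomology} has order $m=A/L$, and its
$i$th standard generator has order $d_i$. So the base of $\widetilde Y$
covers that of $Y$ with degree $m$, and a regular fiber covers its image
with degree $p/m$. It follows that the Euler number of $\widetilde Y$ is
$em^2/p=-A/L^2$. Over the $i$th exceptional fiber lie $m/d_i$ fibers,
each of order
$$
t_i=a_i/d_i=L/L_i.
$$
Let $S$ denote the sum of the Dedekind sums of all these fibers. Then
\begin{equation}
\label{eq:Exact}
-3\,c(Y)=A\Big(n-2-\frac1{L^2}-\sum_i\frac1{a_i^2}\Big)+3-12S.
\end{equation}
By Equation~\eqref{eq:Dedekind}, the fibers over the $i$th exceptional
fiber contribute nothing to $12S$ if $t_i\leq2$, and in any case at most
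$mt_i/d_i\leq A/L_i$. Setting
$$
\epsilon_i=\begin{cases}
a_i^{-2}&\text{if $t_i\leq2$,}\\
a_i^{-2}+L_i^{-1}&\text{if $t_i\geq3$,}
\end{cases}
$$
we conclude that
$$
-3\,c(Y)>A\cdot B,\qquad\text{where}\quad
B=n-2-\frac1{L^2}-\sum_i\epsilon_i.
$$
Since $108/5<22$, the proposition follows whenever $B\geq5/36$.

No prime divides three of the $a_i$, so the least common multiple of any
three of them is at least $6$. In particular $L\geq6$. Suppose that
$L_i\geq6$ for all $i$. If $a_i=2$ then $\epsilon_i=1/4$, and otherwise
$\epsilon_i\leq1/9+1/6=5/18$. Therefore
$$
B\geq n-2-\frac1{36}-\frac{5n}{18}\geq\frac5{36}.
$$

In the remaining cases $n=3$, and after relabeling $L_3\leq5$ and
$(a_1,a_2)$ is one of $(2,2)$, $(2,4)$, $(3,3)$, $(4,4)$, $(5,5)$. In
each case $t_1,t_2\leq2$. If $(a_1,a_2)\neq(2,2)$, then
$\epsilon_1+\epsilon_2\leq5/16$ and $\epsilon_3\leq4/9$, so that
$$
B\geq1-\frac1{36}-\frac5{16}-\frac49>\frac5{36}.
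$$

Finally, suppose the orders are $(2,2,k)$, where $k\geq3$ is necessarily
odd. Then $A=4k$ and $L=2k$, and $\widetilde Y$ has Euler number $-1/k$
and two exceptional fibers of order $k$. These are exchanged by a deck
transformation, so they have the same invariant $b$ modulo $k$, and
$2b\equiv-1\pmod k$. Thus $S=-2s(2,k)$.
Equations~\eqref{eq:Dedekind} and~\eqref{eq:Exact} now give
$$
-3\,c(Y)=2k-\frac5k+3+\frac{(k-1)(k-5)}{k}=3(k-1),
$$
and indeed $4k<22(k-1)$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Inequality}.}
The Dedekind sums in Equations~\eqref{eq:CWSurgery}
and~\eqref{eq:CGSurgery} cancel in $8p\lambda-\rho$, so
$c(S^3_{p/q}(K))=c_{p/q}(K)$. Apply Proposition~\ref{prop:Estimate}.
\qed

\vskip.2cm
\noindent{\bf Proof of Corollary~\ref{cor:NoRoots}.}
By Lemma~\ref{lemma:Easy}, we have $p>0$ and $Y=S^3_{p/q}(K)$ is not an
$L$-space. So its base is $S^2$ and $n\geq3$. Since $\Delta_K$ has no
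root on the unit circle, all the signatures $\sigma_K(\omega)$ vanish,
and the bound on $A$ follows from Theorem~\ref{thm:Inequality}.

Suppose that $|e|=p/A\geq n$. With one of its orientations, $Y$ bounds a
negative-definite star-shaped plumbing whose central weight is at most
$-|e|\leq -n$, and whose other weights are at most $-2$. This graph has
no bad vertices, so $Y$ is an $L$-space~\cite{Plumbed}, a contradiction.
\qed

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Trivial}.}
The polynomial $1$ has no roots and has vanishing second derivative, so
Corollary~\ref{cor:NoRoots} applies.
\qed

\subsection{Examples}

The following cases provide a check on the signs. For the right-handed
trefoil and $p/q=1,2,3,4$, the values of $c_{p/q}$ are $8,6,4,2$. The
orders of the exceptional fibers are $(2,3,5)$, $(2,3,4)$, $(2,3,3)$,
$(2,2,3)$, with $e>0$, and Equation~\eqref{eq:Exact} applied to $-Y$
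gives the same four values. For the figure-eight knot and $p/q=1,2,3$,
the orders are $(2,3,7)$, $(2,4,5)$, $(3,3,4)$, with $e<0$, and both
calculations give $-8$ each time.

Theorem~\ref{thm:Inequality} is optimal up to the constant: $-1/k$
surgery on the right-handed trefoil is $\Sigma(2,3,6k+1)$, for which
$A=36k+6$ and $|c|=8k$.

\section{Knots with a given Alexander polynomial}
\label{sec:Finite}

To deduce Theorem~\ref{thm:Finite} from Theorem~\ref{thm:Inequality}, we
must bound the slope. Hyperbolic geometry does so in terms of the genus,
but we do not yet have a bound on the genus. We will get one by applying
Lemma~\ref{lemma:Genus}, after identifying the surgered manifold when the
slope is large.

\begin{prop}
\label{prop:Large}
For each Laurent polynomial $\Delta$ there is a number $p_0$ with the
following property. Suppose that $\Delta_K=\Delta$, that $|q|\leq8$ and
$p>p_0$, and that $S^3_{p/q}(K)$ is Seifert fibered over $S^2$ with at
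least three exceptional fibers. Then $S^3_{p/q}(K)\cong S^3_{p/q}(J)$ as
oriented manifolds, for a torus knot $J$ with $\Delta_J=\Delta$.
\end{prop}

Consider a sequence of such surgeries $Y=S^3_{p/q}(K)$, in which $K$ may
vary, $\Delta$ and $q$ are fixed, and $p\to\infty$. It suffices to find a
subsequence along which the conclusion holds. We suppress the index of
the sequence and pass to subsequences freely. Bounds and implied
constants are uniform along the sequence. Order the fibers so that $a_n$
is the largest of the $a_i$, and put $A'=a_1\cdots a_{n-1}$ and $Q=|q|$.

\begin{lemma}
\label{lemma:OneFiber}
The numbers $n$ and $A'$ are bounded, and $a_n=O(p)$.
\end{lemma}

\begin{proof}
A Seifert matrix for $K$ is $S$-equivalent to one of size
$2\deg\Delta$, so $|\sigma_K(\omega)|\leq2\deg\Delta$ for all $\omega$.
Theorem~\ref{thm:Inequality} therefore gives $A=O(p)$. In particular
$a_n=O(p)$, $n=O(\log p)$ and $1/|e|=A/p=O(1)$.

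By Equation~\eqref{eq:CWSurgery}, $24\,|\lambda(Y)|=p/Q+O(1)$. By
Equations~\eqref{eq:CWSeifert} and~\eqref{eq:Dedekind},
$$
24\,|\lambda(Y)|\leq\frac pA+\sum_ia_i+O(\log p).
$$
Now $Q\leq8$, while $A\geq12$ because the orders $(2,2,2)$ do not occur.
Hence $na_n\geq p/25$ for large $p$. It follows that
$$
2^{n-1}\leq A'=A/a_n=O(n),
$$
which bounds both $n$ and $A'$.
\end{proof}

We may thus assume that the exterior $N\subset Y$ of the $n$th
exceptional fiber is one fixed oriented Seifert fibered manifold. Its
first homology is generated by $f_1,\dots,f_{n-1}$, with the relations
$a_1f_1=\dots=a_{n-1}f_{n-1}$. Write $Y=N(\gamma)$, where $\gamma$ is the
filling slope. Recall that $\kappa\in H_1(Y)$ is the class of the core of
the surgery on $K$.

\begin{lemma}
\label{lemma:Exterior}
We have $H_1(N)\cong\Z$, and the Alexander polynomial of $N$ is $\Delta$.
Along a subsequence, a generator $\nu$ of $H_1(N)$ maps to
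$\pm Q\kappa\in H_1(Y)$, and $f_n=\pm\kappa$.
\end{lemma}

\begin{proof}
Let $\xi$ be the faithful character with $\xi(\kappa)=\exp(2\pi i/p)$. By
Equation~\eqref{eq:OrbHomology}, the subgroup generated by $h$ has index
at most $A'$. So $\xi(h)\neq1$ for large $p$, and then also
$\xi(f_i)\neq1$ for all $i$. As $\Delta(1)=1$, the left-hand side of
Equation~\eqref{eq:Torsion} is at least a positive constant times $p^2$.

Fix $j<n$. We estimate the right-hand side by using
$|\xi(h)-1|\leq a_i|\xi(f_i)-1|$ for each of the $n-2$ indices
$i\neq j,n$. This gives
$$
|\xi(f_j)-1|\cdot|\xi(f_n)-1|=O(p^{-2}).
$$
Each factor is at least $4/p$, so each is $O(1/p)$. Hence
$f_i=w_i\kappa$ for all $i\leq n$, where the $w_i$ are bounded non-zero
integers, which we may take to be constant. The integers $a_iw_i$ with
$i<n$ are congruent modulo $p$, so they have a common value $w$.
Reversing $\kappa$ if necessary, assume $w>0$.

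Suppose that a prime $\ell$ divides $a_i$ and $a_j$, with $i<j<n$. Then
$(a_i/\ell)f_i-(a_j/\ell)f_j$ is a torsion element of $H_1(N)$. It is
non-zero, as one sees from the map to $\Z/a_i\Z$ sending $f_i$ to $1$ and
the other generators to $0$. Its image in $H_1(Y)$ is zero, because
$a_iw_i=a_jw_j$. This is impossible: $\gamma$ has infinite order in
$H_1(N)$, so the torsion subgroup injects into
$H_1(Y)=H_1(N)/\langle\gamma\rangle$.

Thus $a_1,\dots,a_{n-1}$ are pairwise coprime, and $H_1(N)$ is infinite
cyclic, with a generator $\nu$ for which $f_i=(A'/a_i)\nu$. Moreover
$w=uA'$ for a positive integer $u$, and $\nu$ maps to $u\kappa$. Writing
$\doteq$ for equality up to a factor $\pm T^k$, the Alexander polynomial
of the Seifert fibered manifold $N$ is
\begin{equation}
\label{eq:DeltaN}
\Delta_N(T)\doteq
\frac{(1-T)(1-T^{A'})^{n-2}}{\prod_{i<n}(1-T^{A'/a_i})}.
\end{equation}

Put $v=|w_n|$. We now apply Equation~\eqref{eq:Torsion} to all characters
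with $\xi(h)\neq1$. It says that the two sides of
\begin{equation}
\label{eq:Identity}
\Delta(T^Q)\,(1-T^u)(1-T^v)\doteq\Delta_N(T^u)\,(1-T^Q)(1-T)
\end{equation}
have the same absolute value at each $p$th root of unity $\zeta$ with
$\zeta^w\neq1$. Letting $p\to\infty$, they have the same absolute value
on the whole unit circle. Each side is an integral Laurent polynomial
which is symmetric up to a unit. So their squares agree up to a unit, and
Equation~\eqref{eq:Identity} holds.

Dividing by $(1-T)^2$ and setting $T=1$ gives $uv=Q$. Setting $T$ equal
to a primitive $Q$th root of unity shows that $Q$ divides $u$ or $v$.
Hence $(u,v)$ is $(Q,1)$ or $(1,Q)$. If $Q>1$ and $(u,v)=(1,Q)$, then
$\Delta_N(T)\doteq\Delta(T^Q)$. But $A'/a_i\geq2$ for all $i<n$, so the
right-hand side of Equation~\eqref{eq:DeltaN} begins $1-T+\cdots$, a
contradiction. Thus $(u,v)=(Q,1)$, and Equation~\eqref{eq:Identity} gives
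$\Delta_N\doteq\Delta$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:Large}.}
Let $l\subset\partial N$ be the curve which is null-homologous in $N$,
and let $\mu$ be a dual curve, oriented so that $(\mu,l)$ is a standard
meridian-longitude pair. Then $\mu=\pm\nu$ in $H_1(N)$, and
$\gamma=p\mu+jl$ for some integer $j$. Since $\mu$ meets $\gamma$
algebraically $\pm j$ times, $\mu=\pm jf_n$ in $H_1(Y)$. By
Lemma~\ref{lemma:Exterior}, $j\equiv\pm q\pmod p$. After adding a
multiple of $l$ to $\mu$, we may assume that $j=\pm q$. Then
$$
Y=Z_{p/j}(J),
$$
where $Z=N(\mu)$ is an integral homology sphere and $J$ is the core of
that filling. By Lemma~\ref{lemma:Exterior}, $\Delta_J=\Delta$.

The curve $\mu$ may depend on $p$, but only finitely many curves occur.
Indeed, computing intersection numbers on $\partial N$,
$$
|p\,(\mu\cdot h)+j\,(l\cdot h)|=a_n=O(p),
$$
so $\mu\cdot h$ is bounded; and $l\cdot h\neq0$, since $h=A'\nu$ is
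non-zero in $H_1(N)$. In particular, $\lambda(Z)$ is bounded.

Applying Equation~\eqref{eq:CWSurgery} to both surgery descriptions of
$Y$, we get
$$
\lambda(Z)=\frac{s(j,p)-s(q,p)}{2}+\frac{q-j}{2p}\,\Delta''(1).
$$
If $j=-q$, the right-hand side tends to infinity in absolute value. So
$j=q$ for large $p$, and $\lambda(Z)=0$.

As $A'>1$, the curve $\mu$ is not a fiber, so the fibration of $N$
extends over $Z$. Since $c(Z)=8\lambda(Z)=0$,
Proposition~\ref{prop:Estimate} shows that $Z$ has at most two
exceptional fibers. Therefore $Z=S^3$, $n=3$, and $J$ is a regular fiber,
that is, a torus knot.
\qed

\vskip.2cm
\noindent{\bf Proof of Theorem~\ref{thm:Finite}.}
Let $K$ be hyperbolic with $\Delta_K=\Delta$, and let $Y=S^3_{p/q}(K)$ be
Seifert fibered. Reflection preserves $\Delta$, so we may assume $q>0$.
Put $g=g(K)$ and $D=\deg\Delta$.

If $p=0$, then by Lemma~\ref{lemma:Easy} we have $g=D$, and $Y$ is the
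mapping torus of a periodic map of a surface of genus $D$. There are
finitely many of these. Assume from now on that $p>0$.

Lackenby and Meyerhoff~\cite{LM} proved that two non-hyperbolic filling
slopes on a one-cusped hyperbolic manifold have distance at most $8$.
Thus $q\leq8$. We also have
\begin{equation}
\label{eq:SlopeGenus}
p\leq42\,g,
\end{equation}
by the following standard argument (compare~\cite{Ichihara}). On the
maximal cusp torus of $K$, the slope $p/q$ has length at most
$6$~\cite{Agol,Lackenby}, and the longitude has length at most
$6(2g-1)$~\cite{Agol}. The torus has area at least
$\sqrt3$~\cite{Adams}. Hence $\sqrt3\,p\leq36(2g-1)$.

We claim that $p$ is bounded in terms of $\Delta$. If $Y$ is an
$L$-space, then $g=D$ by Lemma~\ref{lemma:Easy}, and the claim follows
from Inequality~\eqref{eq:SlopeGenus}. Otherwise $Y$ fibers over $S^2$
with at least three exceptional fibers. We may suppose that
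$p>\max(p_0,16D)$. Then Proposition~\ref{prop:Large} gives
$Y\cong S^3_{p/q}(J)$, where $J$ is one of the finitely many torus knots
of genus $D$. Since $p/q\geq2D-1$,
$$
\dim\HFred(Y)=q\sum_{s}\dim A_s^{\red}(J),
$$
which is bounded independently of $p$. Lemma~\ref{lemma:Genus} now bounds
$g$, and Inequality~\eqref{eq:SlopeGenus} bounds $p$.

It remains to see that each of the finitely many slopes gives finitely
many spaces $Y$. There are finitely many lens spaces of order $p$. If $Y$
fibers over $S^2$ with at least three exceptional fibers, then
Theorem~\ref{thm:Inequality} gives
$$
A<22\,\big(4q\,|\Delta''(1)|+2Dp\big),
$$
and $e=\pm p/A$, so there are finitely many possibilities.

If $Y$ fibers over $\RP^2$, then $A=p/4$. The double cover of $Y$ induced
by $S^2\to\RP^2$ fibers over $S^2$, with each exceptional fiber repeated
twice and with Euler number $2e$. It is the only connected double cover
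of $Y$, so it is a surgery on the lift of $K$ to its branched double
cover, and its first homology has order $\frac p2|\Delta(-1)|$. Hence
$2A^2|e|=\frac p2|\Delta(-1)|$, and again there are finitely many
possibilities.

Since only finitely many $Y$ occur, Lemma~\ref{lemma:Genus} bounds the
genus of $K$.
\qed

\subsection{Additional remarks}
\label{subsec:Remarks}

The proof of Lemma~\ref{lemma:Genus} shows what stands between these
results and the equality $\deg\Delta_K=g(K)$. Suppose that $K$ has a
positive Seifert fibered surgery and $\deg\Delta_K<g$. Since
$V_{g-1}\leq V_g+1=1$, we get $V_{g-1}=\dim A_{g-1}^{\red}=1$. So
$\HFKa(K,g)$ has dimension two, with one generator of each parity. The
parity of $\HFred$ does not forbid this. Theorem~\ref{thm:Trivial} rules
it out when $\Delta_K=1$, and Theorem~\ref{thm:Finite} rules it out for
hyperbolic knots whose genus is large in terms of $\Delta_K$. We do not
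know whether it ever occurs.

\end{document}
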